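\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\D}{\mathbb D}

\begin{document}
\title{Unique determination of Riemannian three-manifolds from least
areas of discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a compact Riemannian three-manifold with strictly mean convex
boundary, we prove that the least areas of discs spanning the curves
of an arbitrary subboundary determine the metric on an explicit open
set, and do not determine it outside the closure of this set. A
manifold with spherical boundary is determined by these areas if and
only if its uniquely area minimizing discs are dense.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a compact connected smooth Riemannian three-manifold
whose boundary is nonempty and strictly mean convex. We call such a
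manifold {\it admissible}. Let $\Gamma$ be a nonempty relatively open
subset of $\partial M$, and let $\D$ be the closed unit disc. By a
{\it curve} we mean a smooth embedded circle in $\partial M$.

For a curve $\gamma$, set
$$
A_g(\gamma)=\inf\{\mbox{Area}_g(u);\ u:\D\to M \mbox{ is Lipschitz and }
u\vert_{\partial\D}\mbox{ parametrizes }\gamma\},
$$
with $A_g(\gamma)=\infty$ if $\gamma$ is not contractible in $M$.

We study the following question, raised by Alexakis, Balehowsky and
Nachman \cite{ABN} for $\Gamma=\partial M$:
{\it Do the numbers $A_g(\gamma)$, $\gamma\subset\Gamma$, determine the
metric $g$ up to an isometry fixing $\Gamma$?}

A finite infimum is attained by a smooth embedded minimal disc
$\Sigma$. If $\nu$ is its unit normal and $S$ its shape operator, its
Jacobi operator is
$$
J=\Delta_\Sigma+\vert S\vert^2+\mbox{Ric}(\nu,\nu).
$$
We say that $\gamma$ is {\it regular} if it bounds exactly one least
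area disc $\Sigma(\gamma)$ and the first Dirichlet eigenvalue of $-J$
on this disc is positive. Regular curves are open and dense among
contractible curves (Propositions \ref{p3} and \ref{p4}). We introduce
the {\it visible set}
$$
V=\bigcup\{\Sigma(\gamma);\ \gamma\subset\Gamma\mbox{ is regular}\}.
$$

The first result needs no hypothesis on the interior geometry or
topology.

\begin{theorem}\label{t1}
Let $(M_j,g_j)$, $j=1,2$, be admissible, and let the smooth surface
$\Gamma$ be a relatively open subset of both boundaries. Suppose that
$A_{g_1}(\gamma)=A_{g_2}(\gamma)$ for every curve $\gamma\subset\Gamma$.
Then the same curves in $\Gamma$ are regular for both metrics, the
visible set $V_j$ is an open neighborhood of $\Gamma$ in $M_j$, and
there exists a smooth isometry
$$
F:(V_1,g_1)\to(V_2,g_2),\qquad F\vert_\Gamma=\mbox{\rm Id},
$$
which maps $\Sigma_1(\gamma)$ onto $\Sigma_2(\gamma)$ for every regular
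$\gamma\subset\Gamma$.
\end{theorem}

{\bf Remark 1.} {\it The metric is not determined outside
$\overline V$. Indeed, let $\widetilde g=(1+\chi)g$, where $\chi\ge0$
is smooth and supported in $M\setminus(\overline V\cup\partial M)$. For
a regular curve $\gamma\subset\Gamma$ we have
$$
A_g(\gamma)\le A_{\widetilde g}(\gamma)\le
\mbox{\rm Area}_{\widetilde g}(\Sigma(\gamma))=A_g(\gamma).
$$
By density and continuity, $A_{\widetilde g}=A_g$ on all curves in
$\Gamma$.}

\medskip
{\bf Remark 2.} {\it We do not assume that the metric induced on
$\Gamma$ is known. If it is known, then equality of the areas is needed
only on an open set $\mathcal C$ of curves. The same proof then gives
an isometry between the unions of the discs $\Sigma_j(\gamma)$ over the
regular curves $\gamma\in\mathcal C$.}

\medskip
We call $(M,g)$ {\it area rigid} if every admissible manifold with the
same boundary and the same least areas for all curves is isometric to
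it by a map fixing the boundary. The second result characterizes this
property.

\begin{theorem}\label{t2}
Let $(M,g)$ be admissible. Assume that every curve which is
contractible in $M$ bounds a disc in $\partial M$, as is the case when
$\partial M$ is a sphere. Let $W$ be the union of all discs which are
the only least area disc for their boundary curve. Then $(M,g)$ is area
rigid if and only if $W$ is dense in $M$.
\end{theorem}

In particular, a single foliation of one of the two manifolds is
enough.

\medskip
\noindent{\bf Corollary.} {\it Let $(M,g)$ be an admissible
three-ball. Let $\tau\in C^\infty(M)$ attain its extreme values only on
$\partial M$. Suppose that every other level set of $\tau$ is a
properly embedded minimal disc on which $d\tau\ne0$. Then $(M,g)$ is
area rigid.}

\medskip
{\bf Remark 3.} {\it Our metrics are smooth, whereas \cite{ABN} treats
$C^4$ metrics. Our data are areas of discs, and we make no claim about
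minimizers of higher genus. The assumption on $\partial M$ in Theorem
\ref{t2} serves only to bound the finite values of $A_g$.}

\medskip
With lengths of geodesics in place of areas, the question is the
boundary rigidity problem of Michel \cite{Mi}; see \cite{PU},
\cite{SUV}. The version for areas is motivated by the Ryu--Takayanagi
formula \cite{RT}. In that setting, regions missed by all minimizers
are known as entanglement shadows \cite{Fr}.

The closest earlier work is \cite{ABN}. There uniqueness is proved for
three-balls with known boundary metric which are foliated by area
minimizing discs and are either $C^3$-close to Euclidean or
sufficiently thin or straight. That paper also proves uniqueness near a
boundary point, and sketches a proof for metrics having minimal
foliations from all directions. A covariant argument for foliated
regions of spacetimes is given in \cite{BCFK}. By higher order
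linearization, the areas of nearby minimal surfaces were shown to
determine the induced metric and the second fundamental form of a given
minimal surface in \cite{CLLT} and \cite{CLT}, the latter paper
allowing unknown topology. For conformal perturbations of analytic
metrics in all dimensions, uniqueness and stability under an ampleness
condition are proved in \cite{BLST}. As far as we know, Theorems
\ref{t1} and \ref{t2} are the first results which identify the
determined region for an arbitrary metric and give a necessary and
sufficient condition for rigidity.

Our method comes from the paper of Imanuvilov and Yamamoto \cite{IY} on
semilinear equations (see also \cite{Is}, \cite{JNS}). They take each
solution on a path as a new origin, apply a two-dimensional uniqueness
theorem for potentials there, and deduce that the paths of solutions of
the two equations coincide. We do this for families of minimal discs.
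The passage from areas to the Cauchy data of $J$ is due to \cite{ABN}.
The linear theorem identifies the two discs only conformally, and the
identification could slide as the discs move. We exclude this by the
commutation relations for deformations of a hypersurface, which are
familiar in general relativity \cite{Te}. The resulting local
isometries are glued by the disc exchange of Meeks and Yau \cite{MY1}.

In Section 2 we deduce Theorem \ref{t2} and the Corollary from Theorem
\ref{t1}. Section 3 collects the tools for Theorem \ref{t1}, and
Section 4 contains its proof.

\section{Proof of Theorem 2}

Here $\Gamma=\partial M$. Besides Theorem \ref{t1}, we use Propositions
\ref{p1} and \ref{p4} below. They show that a uniquely minimizing disc
is a limit of discs with regular boundary, so that
$V\subset W\subset\overline V$. If $W$ is not dense, then Remark 1 gives
a metric with the same data and larger volume, and $(M,g)$ is not area
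rigid.

Conversely, let $(M_1,g_1)=(M,g)$, let $(M_2,g_2)$ have the same data,
and let $F$ be the isometry of Theorem \ref{t1}. Denote by $d_j$ the
distance in $M_j$. We claim that there exist $\epsilon_0,C>0$ such that
\begin{equation}\label{lip}
d_2(F(x),F(x'))\le\epsilon+C\epsilon^2\quad\mbox{if } x,x'\in V_1,\quad
\epsilon:=d_1(x,x')\le\epsilon_0.
\end{equation}
The proof uses only that all finite least areas are at most
$\mbox{Area}_g(\partial M)$. Hence the same estimate holds for
$F^{-1}$. All constants below are independent of the points and of the
discs through them.

Let $\rho_j$ be the distance to $\partial M_j$. Choose $r_0>0$ such that
the sets $\{\rho_j\le4r_0\}$ are normal collars contained in $V_j$. The
map $F$ sends the first collar onto the second and preserves $\rho_j$
there. If $\rho_1(x)<3r_0$ and $\epsilon<r_0$, then a shortest path from
$x$ to $x'$ stays in the collar, and (\ref{lip}) follows. So let
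$\rho_1(x)\ge3r_0$. Choose discs $\Sigma\ni x$ and $\Sigma'\ni x'$ with
regular boundaries.

\medskip
{\bf Step 1. A tube around $\Sigma$.}
By Schoen's estimate \cite{Sch}, the second fundamental form of a
two-sided stable minimal surface is bounded at points a fixed distance
from its boundary. So are its derivatives, by elliptic regularity.
These bounds hold uniformly for $\Sigma$, $\Sigma'$ and $F(\Sigma)$ on
$\{\rho_j\ge r_0\}$. Thus, for a uniform $t_0\in(0,r_0/2)$, the maps
$$
E_1(p,t)=\exp_p(t\nu),\qquad E_2(p,t)=\exp_{F(p)}(t\,dF(\nu))
$$
are local diffeomorphisms on
$\mathcal T=(\Sigma\cap\{\rho_1>r_0\})\times(-t_0,t_0)$. The metrics
$\widehat g_j=E_j^*g_j$ are uniformly equivalent to the product metric
and have uniformly bounded derivatives of each order.

Near $\{t=0\}$ we have $E_2=F\circ E_1$, and hence
$\widehat g_1=\widehat g_2$. Taylor's formula in $t$ gives, for the
metrics and their connections,
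\begin{equation}\label{flat}
\vert\widehat g_1-\widehat g_2\vert+
\vert\nabla^{\widehat g_1}-\nabla^{\widehat g_2}\vert
\le C_K\vert t\vert^K\quad\mbox{in }\mathcal T,\qquad
\forall K\in\mathbb N.
\end{equation}

There is a uniform small $r>0$ with the following property. If
$\vert t\vert\le t_0/2$ and $\rho_1(E_1(p,t))\ge2r_0$, then $E_1$ has an
inverse on the ball of radius $3r$ about $E_1(p,t)$ which sends the
center to $(p,t)$. We use these inverses to lift paths to
$\mathcal T$. Lifting the shortest geodesic from $x$ to $x'$, starting
at $(x,0)$, we obtain a point $\widehat x'$ over $x'$ at which
$\vert t\vert\le\epsilon$.

\medskip
{\bf Step 2. A path in $\Sigma'$.}
We construct a path $c$ in $\Sigma'$, of uniformly bounded length and
starting at $x'$, whose lift $\widehat c$ from $\widehat x'$ satisfies
\begin{equation}\label{close}
\vert t\vert\le C\epsilon^\beta\quad\mbox{along }\widehat c
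\end{equation}
with a uniform $\beta>0$. The lift will end either on $\{t=0\}$ or over
$\{\rho_1=2r_0\}$.

Let $c_0$ be a shortest path in $\Sigma'$ from $x'$ to
$\{\rho_1\le2r_0\}$. Intrinsic discs of radius $r$ centered on $c_0$
have area at least $r^2/C$. Such discs are disjoint when their centers
are $3r$ apart along $c_0$. Since the area of $\Sigma'$ is uniformly
bounded, so is the length of $c_0$.

As long as the lift of $c_0$ satisfies $\vert t\vert\le t_0/2$, the
coordinate $t$ defines a function $w$ on the intrinsic disc of radius
$2r$ about the current point of $c_0$. Clearly
$\vert\nabla w\vert\le1$. If $\nu'$ is the normal of $\Sigma'$, then
$\Delta_{\Sigma'}w=\Delta t-\nabla^2t(\nu',\nu')$ by minimality. Since
$\Sigma$ is minimal, $\vert\Delta t\vert\le C\vert t\vert$. Moreover
$\nabla^2t(\nabla t,\cdot)=0$, and the component of $\nu'$ orthogonal
to $\nabla t$ has length $\vert\nabla w\vert$. Therefore
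$$
\vert\Delta_{\Sigma'}w\vert\le C(\vert w\vert+\vert\nabla w\vert).
$$
Harnack's inequality and the interior gradient estimate yield
\begin{equation}\label{harn}
\vert\nabla w(p)\vert\le C_1\vert w(p)\vert/\sigma
\end{equation}
whenever $p$ is within $r$ of the current point and $w$ has no zero in
the open disc of radius $\sigma\le r$ about $p$.

Follow $c_0$ until it ends, or until the closed disc of radius $r$
about the current point first contains a zero of $w$. Up to this moment
(\ref{harn}) holds along $c_0$ with $\sigma=r$, and so
$\vert w\vert\le C\epsilon$. In particular, the lift exists up to this
moment if $\epsilon_0$ is small.

If we have stopped because of a zero, continue along a shortest
geodesic to a nearest zero. When the remaining distance is $\sigma$,
integration of (\ref{harn}) gives
$\vert w\vert\le C\epsilon(r/\sigma)^{C_1}$. We also have
$\vert w\vert\le\sigma$. Hence $\vert w\vert^{1+C_1}\le C\epsilon$,
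which proves (\ref{close}) with $\beta=1/(1+C_1)$.

\medskip
{\bf Step 3. Comparison of two curves in $M_2$.}
Near the end point of $\widehat c$ we have $E_2=F\circ E_1$. We already
know this if the end point lies on $\{t=0\}$. In the other case the
relevant normal segments lie in the collar, where $F$ maps geodesics to
geodesics.

Choose an orthonormal frame at the end point. Let $e_j$ be its
$\widehat g_j$-parallel transport along $\widehat c$, and let $u_j$ be
the vector of components of the velocity of $\widehat c$ in the frame
$e_j$. By (\ref{flat}) with $K\beta\ge2$, (\ref{close}) and Gronwall's
inequality,
$$
\vert u_1-u_2\vert\le C\epsilon^2.
$$

Since $c\subset V_1$, the frame $d(F\circ E_1)e_1$ is orthonormal and
parallel along $F\circ c$. The frame $dE_2\,e_2$ is orthonormal and
parallel along $E_2\circ\widehat c$. These frames solve the equations
$\dot\xi=\sum_iu_j^iH_i(\xi)$, $j=1,2$, where the $H_i$ are the standard
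horizontal fields on the compact orthonormal frame bundle of $M_2$.
They agree at the end point. Gronwall's inequality gives
$$
d_2(F(x'),E_2(\widehat x'))\le C\epsilon^2.
$$
Finally, (\ref{flat}) along the lifted geodesic from $(x,0)$ to
$\widehat x'$ gives
$d_2(F(x),E_2(\widehat x'))\le\epsilon+C\epsilon^2$. This proves
(\ref{lip}).

\medskip
{\bf Step 4. Extension of $F$.}
Assume that $W$, and hence $V_1$, is dense. By (\ref{lip}), $F$ extends
continuously to $M_1$. Subdividing paths, we see that the extension
does not increase distances. It is injective by the estimate for
$F^{-1}$.

By invariance of domain and the identification of the collars, its
image is open. The image is also compact, so it equals $M_2$. Thus
$V_2$ is dense, and the inverse map does not increase distances either.
By the Myers--Steenrod theorem, the extension is a smooth isometry.
$\blacksquare$

\medskip
{\bf Proof of the Corollary.} Let $\Sigma$ be a least area disc whose
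boundary is that of a leaf $\{\tau=c\}$. If $\max_\Sigma\tau>c$, then
$\Sigma$ touches another leaf from one side at an interior point. This
contradicts the strong maximum principle. The minimum is treated in the
same way. Hence $\Sigma=\{\tau=c\}$, so $W$ contains the interior of
$M$, and Theorem \ref{t2} applies. $\blacksquare$

\section{Preliminaries for the proof of Theorem 1}

\noindent{\bf Notations.} Curves carry the $C^\infty$ topology. Nearby
curves differ by diffeomorphisms of $M$ close to the identity, so
$A=A_g$ is continuous. For a curve $\gamma$ with $A(\gamma)<\infty$, we
fix coordinates $(\theta,y)$, $\theta\in\mathbb R/2\pi\mathbb Z$, on an
annulus in $\partial M$ such that $\gamma=\{y=0\}$. They are chosen
without reference to the metric. For a small smooth function
$v(\theta)$, we set $\gamma_v=\{y=v(\theta)\}$.

Let $m$ be the unit normal of $\gamma$ in $\partial M$ with
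$k:=\langle\partial_y,m\rangle>0$, and let
$l=\vert\partial_\theta\vert$. Then $kl$ is the area density of
$\partial M$ in these coordinates. For a least area disc spanning
$\gamma$, let $\eta$ be the outward conormal, and orient $\nu$ by
$\langle\nu,m\rangle>0$. If $N$ is the outward normal of $\partial M$,
then the contact angle $\alpha\in(0,\pi)$ is defined by
\begin{equation}\label{angle}
m=\cos\alpha\,\eta+\sin\alpha\,\nu,\qquad
N=\sin\alpha\,\eta-\cos\alpha\,\nu.
\end{equation}
A {\it Jacobi field} is a solution of $J\phi=0$ which is smooth up to
the boundary. For regular $\gamma$, we write
$\Lambda(\phi\vert_\gamma)=\partial_\eta\phi$ for the
Dirichlet-to-Neumann map of $J$.

\medskip
We recall the classical facts on the Plateau problem.

\begin{proposition}\label{p1}
Let $(M,g)$ be admissible and $A(\gamma)<\infty$.

{\bf A)} A least area disc exists. Every such disc is smoothly
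embedded, meets $\partial M$ only along $\gamma$, and is transverse to
$\partial M$.

{\bf B)} Two different least area discs spanning $\gamma$ have disjoint
interiors.

{\bf C)} If $\gamma_i\to\gamma$ and $\Sigma_i$ are least area discs
spanning $\gamma_i$, then a subsequence converges smoothly, up to the
boundary, to a least area disc spanning $\gamma$.
\end{proposition}

Parts A) and B) are due to Meeks and Yau \cite{MY1}, \cite{MY2}, who
build on \cite{Mo} and \cite{HH}. Transversality follows from Hopf's
lemma. Part C) is the usual compactness of minimizers. Conformal
parametrizations normalized at three boundary points have a weak $H^1$
limit spanning $\gamma$. Their energies converge to $A(\gamma)$, so the
convergence is strong and the limit is a minimizer. The interior and
boundary estimates of \cite{Mo}, \cite{HH} make the convergence smooth.

Next let $f(s,\cdot):\D\to M$ be a smooth family of immersions, with
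$s=(s_1,\dots,s_n)$. Denote the induced metric by $h$, and define $S$ by
$\nabla_X\nu=df(SX)$. With $\partial_a=\partial/\partial s_a$, write
\begin{equation}\label{split}
\partial_af=\phi_a\nu+df(Y_a),
\end{equation}
where $\phi_a$ is a function and $Y_a$ is a vector field on $\D$.

\begin{proposition}\label{p2}
With $\nabla^h$ denoting the gradient for $h$, we have
\begin{align}
\nabla_a\nu&=df(SY_a-\nabla^h\phi_a),\label{v1}\\
\partial_ah&=\mathcal L_{Y_a}h+2\phi_a\,h(S\cdot,\cdot),\label{v2}\\
\partial_a\phi_b-\partial_b\phi_a&=Y_a\phi_b-Y_b\phi_a,\label{v3}\\
\partial_aY_b-\partial_bY_a-[Y_a,Y_b]&=
\phi_b\nabla^h\phi_a-\phi_a\nabla^h\phi_b.\label{v4}
\end{align}
\end{proposition}

{\bf Proof.} For a vector field $X$ on $\D$ independent of $s$,
$$
\nabla_a(df(X))=\nabla_X\partial_af=
\big(X\phi_a-h(SX,Y_a)\big)\nu+df(\phi_aSX+\nabla_XY_a).
$$
Differentiating $\langle\nu,df(X)\rangle=0$ and
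$\vert df(X)\vert^2=h(X,X)$, we obtain (\ref{v1}) and (\ref{v2}). It
follows that
\begin{align*}
\nabla_a\partial_bf={}&\big(\partial_a\phi_b+Y_b\phi_a-h(SY_a,Y_b)\big)\nu\\
&+df\big(\partial_aY_b+\nabla_{Y_b}Y_a-\phi_b\nabla^h\phi_a
+\phi_aSY_b+\phi_bSY_a\big).
\end{align*}
The left-hand side is symmetric in $a$ and $b$. The normal and
tangential parts of this symmetry are (\ref{v3}) and (\ref{v4}).
$\blacksquare$

\begin{proposition}\label{p3}
The regular curves form an open set. If $\gamma$ is regular, then
$\Sigma(\gamma_v)$ depends smoothly on the parameters of any smooth
family of small functions $v$. The normal velocity of
$\Sigma(\gamma_{sv})$ at $s=0$ is the Jacobi field with boundary values
$vk\sin\alpha$. At $s=0$ and for fixed $\theta$,
\begin{equation}\label{first}
\frac d{ds}A(\gamma_{sv})=\int_0^{2\pi}v\,kl\cos\alpha\,d\theta,\qquad
\frac d{ds}\cos\alpha=\sin\alpha\,\Lambda(vk\sin\alpha)+cv,
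\end{equation}
where the smooth function $c$ does not depend on $v$.
\end{proposition}

{\bf Proof.} By transversality, a neighborhood of $\Sigma(\gamma)$ is a
product $\D\times(-\delta,\delta)$ whose coordinates extend
$(\theta,y)$. The linearization at $u=0$ of the mean curvature of a
graph $y=u$ is $-J(\langle\partial_y,\nu\rangle u)$. This operator is
invertible under Dirichlet conditions. The implicit function theorem
and Schauder theory give a unique small minimal graph with boundary
$\gamma_v$, depending smoothly on $v$.

By Proposition \ref{p1} C) and uniqueness for $\gamma$, this graph is
the only least area disc spanning $\gamma_v$ when $v$ is small. The
first eigenvalue stays positive, so $\gamma_v$ is regular.

The first formula in (\ref{first}) is the first variation of area. For
the second, use $\cos\alpha=-\langle\nu,N\rangle$. The boundary
velocity is $v\partial_y=\phi\nu+Y$, where $Y$ is $v$ times a fixed
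vector field tangent to the disc. By (\ref{v1}) and (\ref{angle}),
$$
\frac d{ds}\cos\alpha=\sin\alpha\,\partial_\eta\phi-\langle SY,N\rangle
-v\langle\nu,\nabla_{\partial_y}N\rangle.\qquad\blacksquare
$$

Regularity can be read from the data. Generic uniqueness of least area
discs was proved earlier in \cite{Co}.

\begin{proposition}\label{p4}
Let $A(\gamma)<\infty$, $v\ge0$, $v\not\equiv0$, and set
$a(s)=A(\gamma_{sv})$.

{\bf A)} If $a(s)\ge a(0)+\ell s-Cs^2$ for some constants $\ell,C$ and
all small $\vert s\vert$, then $\gamma$ is regular.

{\bf B)} The curve $\gamma_{sv}$ is regular for almost every small $s$.
\end{proposition}

{\bf Proof.} Let $X$ be a vector field on $M$ which is tangent to
$\partial M$ and equals $v\partial_y$ near $\gamma$ in $\partial M$. Let
$\Psi_s$ be its flow.

A) For any least area disc $\Sigma$ spanning $\gamma$, we have
$a(s)\le\mbox{Area}(\Psi_s\Sigma)$, with equality at $s=0$. Hence
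$\ell=\int v\,kl\cos\alpha\,d\theta$. By Proposition \ref{p1} B) and
Hopf's lemma, the contact angles of two different least area discs
differ at every point of $\gamma$. They would therefore give different
values of $\ell$. So $\Sigma$ is unique.

Since $\Sigma$ is a minimizer, the first eigenvalue of $-J$ is
nonnegative. Suppose that it is zero, with eigenfunction $\psi>0$ in
the interior. Let $\Sigma_r$ be a variation of $\Sigma$ with fixed
boundary and normal velocity $\psi$, and set
$b(s,r)=\mbox{Area}(\Psi_s\Sigma_r)$. At the origin,
$\partial_rb=\partial_r^2b=0$. If $H_r$ is the mean curvature of
$\Sigma_r$, then
$$
\partial_sb(0,r)=\int_{\Sigma_r}H_r\langle X,\nu_r\rangle
+\int_\gamma\langle X,\eta_r\rangle.
$$
At $r=0$ we have $H_r=0$, $\partial_rH_r=-J\psi=0$ and
$\partial_r\eta_r=(\partial_\eta\psi)\nu$. Hopf's lemma gives
$$
\kappa:=\partial_r\partial_sb(0,0)=
\int_\gamma vk\sin\alpha\,\partial_\eta\psi<0.
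$$
For every fixed $R>0$, it follows that
$$
a(s)\le b(s,Rs)=a(0)+\ell s+
\big(\tfrac12\partial_s^2b(0,0)+R\kappa\big)s^2+O(\vert s\vert^3).
$$
For large $R$ this contradicts the assumption.

B) Transporting a least area disc for $\gamma_{sv}$ by $\Psi_{s'-s}$
gives
$$
a(s')\le a(s)+\ell_s(s'-s)+C(s'-s)^2
$$
with a uniform $C$. Thus $a(s)-Cs^2$ is concave, and it has a second
order Taylor expansion at almost every point. At each such point we
apply A) to $\gamma_{sv}$. $\blacksquare$

\medskip
The linear uniqueness theorem that we need goes back to Sylvester
\cite{Sy} and Nachman \cite{Na}. The form below is Theorem 1.2 of
\cite{IUY} for data on the whole boundary.

\begin{proposition}\label{p5}
Let $\sigma_1,\sigma_2$ be smooth positive definite symmetric matrix
functions on $\D$. Suppose that the equations
$\mbox{\rm div}(\sigma_j\nabla u)=0$ have the same Cauchy data
$(u,\sigma_j\nabla u\cdot n)$ on $\partial\D$, where $n$ is the outward
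normal. Then there exists a $C^8$ diffeomorphism $\Phi$ of $\D$, equal
to the identity on $\partial\D$, such that
$$
\sigma_2\circ\Phi=\vert\det D\Phi\vert^{-1}D\Phi\,\sigma_1(D\Phi)^T.
$$
\end{proposition}

The last proposition is proved by the standard duality argument of Lax
and Malgrange.

\begin{proposition}\label{p6}
Let $q\in C^\infty(\D)$, and assume that the Dirichlet problem for
$L=\Delta+q$ is uniquely solvable. At any interior point $z_0$, the
vector
$(\phi,\phi_z,\phi_{\overline z},\phi_{zz},\phi_{\overline z\,\overline z})$
takes every value in $\mathbb C^5$ as $\phi$ ranges over the smooth
complex solutions of $L\phi=0$ in $\D$.
\end{proposition}

{\bf Proof.} Let $T$ be a linear combination of these five functionals
which vanishes on all solutions. Regard $T$ as a distribution, and
solve $LG=T$, $G\vert_{\partial\D}=0$. Green's formula gives
$\partial_nG=0$ on $\partial\D$. By unique continuation, $G$ is
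supported at $z_0$. Since $T$ has order at most two,
$G=c\delta_{z_0}$. But $T$ contains no term
$\partial_z\partial_{\overline z}\delta_{z_0}$, so $c=0$ and $T=0$.
$\blacksquare$

\section{Proof of Theorem 1}

All curves in this section lie in $\Gamma$. Objects belonging to
$(M_j,g_j)$ carry the index $j$.

\medskip
{\bf Step 1. Regular curves.}
If $\gamma$ is regular for $g_1$, then the function
$A_{g_2}(\gamma_{sv})=A_{g_1}(\gamma_{sv})$ is smooth near $s=0$ by
Proposition \ref{p3}. By Proposition \ref{p4} A), $\gamma$ is regular
for $g_2$. The converse follows by symmetry.

Given $p\in\Gamma$, take a small circle through $p$, and apply
Proposition \ref{p4} B) with $v$ vanishing at $p$. We obtain a regular
curve through $p$. Hence $\Gamma\subset V_j$.

\medskip
{\bf Step 2. The boundary metric and the contact angle.}
Let $(x_1,x_2)$ be coordinates on $\Gamma$ centered at $p$, and let
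$\mathfrak a_j$ be the area density of $g_j$ at $p$. We claim that
\begin{equation}\label{dens}
\lim_{\epsilon\to0}\frac{A_{g_j}(\{x_1^2+x_2^2=\epsilon^2\})}
{\pi\epsilon^2}=\mathfrak a_j.
\end{equation}
The disc in $\Gamma$ gives the upper bound.

For the lower bound, extend $x_1,x_2$ to boundary normal coordinates,
and set $\omega=\mathfrak a_j\chi x_1dx_2$. Given $\delta>0$, take for
$\chi$ a logarithmic cutoff which equals one near $p$, has small
support, and makes $\vert x_1d\chi\vert$ uniformly small. Then
$\vert d\omega\vert\le1+\delta$ on $M_j$. By Stokes' formula, for small
$\epsilon$ every spanning disc has area at least
$\mathfrak a_j\pi\epsilon^2/(1+\delta)$. This proves (\ref{dens}).

Thus the area densities agree on $\Gamma$, that is, $k_1l_1=k_2l_2$.
The first formula in (\ref{first}) now gives
$\alpha_1=\alpha_2=:\alpha$ along every regular curve. We differentiate
this equality along $\gamma_{sv}$. By the second formula in
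(\ref{first}), there is a smooth function $c$ such that
\begin{equation}\label{dn}
\Lambda_1(vk_1\sin\alpha)-\Lambda_2(vk_2\sin\alpha)=cv,\qquad
\forall v\in C^\infty(\gamma).
\end{equation}
In the coordinate $\theta$, the principal symbol of $\Lambda_j$ is
$\vert\xi\vert/l_j$. Therefore $k_1/l_1=k_2/l_2$, and so $k_1=k_2$ and
$l_1=l_2$. Tangent vectors of regular curves are dense in $T\Gamma$.
Hence $g_1$ and $g_2$ induce the same metric on $\Gamma$.

\medskip
{\bf Step 3. The linear problem at each regular curve.}
Let $\gamma$ be regular, and let $w_j$ be the Jacobi field on
$\Sigma_j(\gamma)$ with boundary value $1$. Since the first eigenvalue
is positive, $w_j>0$. A function $\phi=w_ju$ is a Jacobi field if and
only if $\mbox{div}(w_j^2\nabla u)=0$. In that case, with
$f=u\vert_\gamma$,
$$
w_j^2\partial_{\eta_j}u=\Lambda_jf-f\Lambda_j1\quad\mbox{on }\gamma.
$$
By (\ref{dn}), $\Lambda_1-\Lambda_2$ is a multiplication operator. So
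the right-hand side does not depend on $j$.

Identify both discs with $\D$ by diffeomorphisms extending the
coordinate $\theta$, and let $h_j$ be the induced metrics. Proposition
\ref{p5} applies to $\sigma_j=w_j^2\sqrt{\det h_j}\,h_j^{-1}$. Since
$\det\sigma_j=w_j^4$, it gives a conformal diffeomorphism
$$
\Phi_\gamma:\Sigma_1(\gamma)\to\Sigma_2(\gamma),\qquad
\Phi_\gamma\vert_\gamma=\mbox{Id},\qquad w_2\circ\Phi_\gamma=w_1.
$$
Being conformal, $\Phi_\gamma$ is unique and smooth up to the boundary.
It satisfies $d\Phi_\gamma(\eta_1)=\eta_2$, because it preserves length
along $\gamma$. Moreover, for Jacobi fields $\phi^{(j)}$ on
$\Sigma_j(\gamma)$,
\begin{equation}\label{jac}
\phi^{(1)}=\phi^{(2)}\mbox{ on }\gamma\quad\Longrightarrow\quad
\phi^{(1)}=\phi^{(2)}\circ\Phi_\gamma.
\end{equation}

These maps depend smoothly on the curve. To see this, fix a conformal
diffeomorphism $H:\Sigma_1(\gamma)\to\D$. Let
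$H_{j,v}:\Sigma_j(\gamma_v)\to\mathbb R^2$ be the harmonic map whose
boundary values, as functions of $\theta$, are those of $H$. Conformal
invariance gives
$$
H_{2,v}\circ\Phi_{\gamma_v}=H_{1,v}.
$$
Both $H_{j,0}$ are thus diffeomorphisms onto $\D$. By Proposition
\ref{p3} and Schauder theory, $H_{j,v}$ depends smoothly on $v$ and
remains a diffeomorphism onto $\D$ for small $v$.

For a smooth family $v(s)$ with $v(0)=0$, set
$$
f_j(s,\cdot)=H_{j,v(s)}^{-1}.
$$
These maps are smooth, they agree on $\partial\D$, and
$f_2(s,\cdot)=\Phi_{\gamma_{v(s)}}\circ f_1(s,\cdot)$. The metrics
$h_1,h_2$ which they induce on $\D$ are conformal to each other for
every $s$.

Decompose $\partial_af_j$ as in (\ref{split}). On $\partial\D$ the two
velocities are the same vector tangent to $\Gamma$, and the contact
angles agree. By (\ref{angle}), the normal components and the vector
fields $Y_{j,a}$ therefore agree on $\partial\D$. The normal components
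are Jacobi fields, so by (\ref{jac}) they agree in $\D$. We obtain
\begin{equation}\label{both}
\partial_af_j=\phi_a\nu_j+df_j(Y_{j,a}),\qquad
Z_a:=Y_{2,a}-Y_{1,a}=0\quad\mbox{on }\partial\D,
\end{equation}
where $\phi_a$ is independent of $j$.

\medskip
{\bf Step 4. The tangential velocities agree.}
We prove that $Z_a=0$ in $\D$. Consider first $s=0$, where
$h_j=e^{2u_j}\vert dz\vert^2$. Each one-parameter family $v(s)$ gives a
pair $(\phi,Z)$ as in (\ref{both}). Every real Jacobi field $\phi$
occurs in such a pair, by Proposition \ref{p3}. In the coordinate $z$,
the Jacobi equation reads $\Delta\phi+q\phi=0$ with a smooth $q$.

Any two families $v(s)$ and $v'(s')$ lie in the two-parameter family
$v(s)+v'(s')$. The left-hand side of (\ref{v3}) is the same for $j=1,2$.
Subtracting, we find that any two pairs satisfy
\begin{equation}\label{sym}
d\phi'(Z)=d\phi(Z').
\end{equation}
By Proposition \ref{p6}, near any interior point there are two Jacobi
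fields with independent differentials. Taking them for $\phi'$ in
(\ref{sym}), we see that $Z$ is a linear function of $d\phi$ with
smooth coefficients. Thus there are unique smooth functions $b_1,b_2$
in the open disc such that, for all pairs,
\begin{equation}\label{lin}
Z^z:=dz(Z)=b_1\phi_z+b_2\phi_{\overline z}.
\end{equation}

Since $h_1$ and $h_2$ are conformal for every $s$, the quantity
$e^{-2u_j}(\partial_sh_j)(\partial_{\overline z},\partial_{\overline z})$
at $s=0$ does not depend on $j$. Also
$(\mathcal L_Yh_j)(\partial_{\overline z},\partial_{\overline z})
=e^{2u_j}\partial_{\overline z}Y^z$. Hence (\ref{v2}) gives
\begin{equation}\label{dbar}
\partial_{\overline z}Z^z=\mu\phi,
\end{equation}
where $\mu$ depends only on the two discs at $s=0$.

We insert (\ref{lin}) into (\ref{dbar}) and use
$4\phi_{z\overline z}=-q\phi$. This yields
$$
b_2\phi_{\overline z\,\overline z}+(\partial_{\overline z}b_1)\phi_z
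+(\partial_{\overline z}b_2)\phi_{\overline z}
-\big(\tfrac14qb_1+\mu\big)\phi=0
$$
for all real Jacobi fields, and so for all complex ones. By Proposition
\ref{p6}, $b_2=0$ and $b_1$ is holomorphic.

Choose $\phi$ with nonconstant boundary values. Then $\phi_z\ne0$ on an
arc of $\partial\D$. By (\ref{both}), $b_1=Z^z/\phi_z$ tends to zero on
this arc. Therefore $b_1\equiv0$, and $Z=0$ for every pair.

If we reparametrize $f_1$ and $f_2$ by the same family of
diffeomorphisms of $\D$, then the same vector field is added to both
tangential velocities. So the vanishing of $Z$ does not depend on the
parametrization. We may therefore take any $\gamma_{v(s)}$ as the base
curve in the argument above. We conclude that
\begin{equation}\label{Y}
Y_{1,a}=Y_{2,a}\quad\mbox{for every family and all small }s.
\end{equation}

\medskip
{\bf Step 5. An isometry near each disc.}
By (\ref{Y}), the left-hand side of (\ref{v4}) is the same for $j=1,2$.
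Hence any two Jacobi fields $\phi,\phi'$ satisfy
$$
(e^{-2u_1}-e^{-2u_2})(\phi'\,d\phi-\phi\,d\phi')=0.
$$
At a given interior point, Proposition \ref{p6} lets us choose
$\phi'\ne0$, $\phi=0$ and $d\phi\ne0$. Thus $u_1=u_2$. In other words,
$\Phi_\gamma$ is an isometry for every regular $\gamma$.

Now take the family $v(s)\equiv s$. By (\ref{both}) and (\ref{Y}), the
metric
$$
f_j^*g_j=\phi^2ds^2+h_j(dz+Yds,\,dz+Yds)
$$
does not depend on $j$. The Jacobi field $\phi$ has positive boundary
values, so it is positive on $\D$. For small $\delta$, the map $f_j$ is
therefore a diffeomorphism of $(-\delta,\delta)\times\D$ onto an open
neighborhood $U_j(\gamma)$ of $\Sigma_j(\gamma)$ in $M_j$. This
neighborhood is foliated by discs with regular boundaries. In
particular, $V_j$ is open. The map
$$
F_\gamma=f_2\circ f_1^{-1}:U_1(\gamma)\to U_2(\gamma)
$$
is an isometry. It is the identity on $U_1(\gamma)\cap\partial M_1$, and
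it restricts to $\Phi_\gamma$ on $\Sigma_1(\gamma)$.

\medskip
{\bf Step 6. Gluing.}
Let $\gamma,\gamma'$ be regular, and let $\mathcal G$ be the set of
points of $U_1(\gamma)\cap U_1(\gamma')$ near which
$F_\gamma=F_{\gamma'}$. Both maps fix the boundary and preserve normal
geodesics, so $\mathcal G$ contains all boundary points of this
intersection. At an interior point, the germ of an isometry is
determined by its value and its differential. Hence $\mathcal G$ is
open and closed in the intersection. It follows that
\begin{equation}\label{prop}
\mathcal G\mbox{ contains every connected subset of }
U_1(\gamma)\cap U_1(\gamma')\mbox{ which meets }\partial M_1.
\end{equation}

Set $\Sigma=\Sigma_1(\gamma)$, and let
$x\in\Sigma\cap\Sigma_1(\gamma')$ be an interior point. We show that
$x\in\mathcal G$. Let $s$ be the function on $U_1(\gamma')$ whose level
sets are the leaves $\Sigma'_s$ of Step 5.

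If $s\vert_\Sigma$ is constant near $x$, then
$\Sigma=\Sigma_1(\gamma')$ by unique continuation for minimal surfaces,
and (\ref{prop}) applies. Otherwise, by Sard's theorem, $x$ is a limit
of points of $\Sigma\cap\Sigma'_s$ with $s$ a regular value on both
$\Sigma$ and $\partial\Sigma$. For such $s$, the intersection is a
compact one-manifold with boundary in $\partial M_1$.

This one-manifold has no closed component. Indeed, a closed component
would bound discs $D\subset\Sigma$ and $D'\subset\Sigma'_s$. Exchanging
them, and using that both surfaces have least area, we see that $D$ and
$D'$ have equal area. Then $(\Sigma\setminus D)\cup D'$ is a least area
disc spanning $\gamma$. But it has a fold along $\partial D$, by
transversality, and rounding the fold decreases the area. This is a
contradiction.

So every component meets $\partial M_1$, and it lies in $\mathcal G$ by
(\ref{prop}). Since $\mathcal G$ is closed, $x\in\mathcal G$.

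We may thus define $F:V_1\to V_2$ by $F=\Phi_\gamma$ on
$\Sigma_1(\gamma)$. Applying (\ref{prop}) to each leaf of $U_1(\gamma)$,
we see that $F=F_\gamma$ on $U_1(\gamma)$. Hence $F$ is a smooth local
isometry which fixes $\Gamma$. The same construction with the indices
exchanged gives a map equal to $\Phi_\gamma^{-1}$ on each
$\Sigma_2(\gamma)$, and this map is the inverse of $F$. Theorem
\ref{t1} is proved. $\blacksquare$

\end{document}
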